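\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand\bZ{\mathbb Z}\newcommand\bQ{\mathbb Q}\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}\newcommand\bH{\mathbb H}
\newcommand\Zp{{\bZ_p}}\newcommand\Qp{{\bQ_p}}\newcommand\Qpb{\overline{\bQ}_p}
\newcommand\cO{\mathcal O}\newcommand\cR{\mathcal R}\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}\newcommand\cL{\mathcal L}
\newcommand\gp{\mathfrak p}\newcommand\kk{\mathbf k}
\newcommand\BB{\mathbf B}\newcommand\ZZ{\mathbf Z}\newcommand\TT{\mathbf T}\newcommand\WW{\mathbf W}
\newcommand\tA{\widetilde{\mathbf A}}
\newcommand\HH{\mathrm H}\newcommand\RG{\mathrm R\Gamma}
\newcommand\dR{\mathrm{dR}}\newcommand\BF{\mathrm{BF}}
\DeclareMathOperator\ad{ad}\DeclareMathOperator\Gal{Gal}\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\GL{GL}\DeclareMathOperator\SL{SL}\DeclareMathOperator\Sel{Sel}
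\DeclareMathOperator\Spec{Spec}\DeclareMathOperator\Fil{Fil}\DeclareMathOperator\tr{tr}
\DeclareMathOperator\pol{pol}\DeclareMathOperator\diag{diag}\DeclareMathOperator\len{length}
\DeclareMathOperator\cha{char}\DeclareMathOperator\ord{ord}\DeclareMathOperator\Sym{Sym}

\newtheorem{THM}{Theorem}\renewcommand\theTHM{\Alph{THM}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{propA}{Proposition}[section]

\title[The adjoint main conjecture in arbitrary slope]{The main conjecture for the adjoint of a modular form of arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kato's cyclotomic main conjecture for the adjoint of a newform whose mod $p$ Galois representation has large image and is irreducible at $p$. The weight $k\ge2$, the slope and the power of $p$ in the level are arbitrary. The zeta elements come from a single class over the universal deformation ring. We obtain them by showing that Beilinson--Flach classes generate the determinant of Galois cohomology over a product of two deformation spaces.
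\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a cuspidal newform of weight $k\ge2$, with $p$-normalized periods $\Omega_f^\pm$. Hida \cite{Hid} discovered that the number
\[
\frac{L(\ad f,1)}{\pi^{k+1}\Omega_f^+\Omega_f^-}
\]
measures the congruences between $f$ and other eigenforms. Wiles \cite{Wil} and Diamond--Flach--Guo \cite{DFG} identified it with the order of a Selmer group. This identity can be deformed in two directions. For the weight direction, Maksoud \cite{Mak} constructs a canonical generator of the congruence ideal of a Hida family and relates it to the adjoint Selmer group. In the cyclotomic direction one twists $\ad f$ by characters of $p$-power conductor. The twisted values are no longer congruence numbers over $\bQ$, and the expected identity is the main conjecture of Coates and Schmidt \cite{CS}.

For ordinary $f$, Urban \cite{Urb1} approached one divisibility through Eisenstein congruences. Loeffler and Zerbes \cite{LZ2} bounded the Selmer group by means of Beilinson--Flach classes, after twisting by a suitable non-trivial Dirichlet character; see \cite{KRV} for Hida families. B\"uy\"ukboduk, Lei and Venkat \cite{BLV} proved one inclusion for certain non-ordinary forms of level prime to $p$, again after a twist. Euler systems for the adjoint have also been constructed by Urban \cite{Urb2} and announced by Sangiovanni Vincentelli and Skinner.

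For a general $f$, for instance one that is supercuspidal at $p$, there is no $p$-adic $L$-function. Kato's formulation of the main conjecture \cite{Kat} still makes sense. It predicts that a certain zeta element exists and generates the determinant of Iwasawa cohomology. The aim of this article is to prove both predictions, without an auxiliary twist and with no condition on the slope.

Fix a prime $p\ge7$ and an isomorphism $\bC\simeq\Qpb$. Let $\cO$ be the ring of integers of a large enough finite extension of $\Qp$. Let $V_f$ be the cohomological Galois representation of $f$, let $T_f$ be a stable $\cO$-lattice in its dual, and let $\bar\rho$ be the reduction of $T_f$. We assume throughout:
\begin{equation}\tag{SS}\label{SS}
\text{$\bar\rho(G_\bQ)$ contains a conjugate of $\SL_2(\bF_p)$, and $\bar\rho_{|G_{\Qp}}$ is absolutely irreducible.}
\end{equation}
Choose bases $\gamma^\pm$ of the eigenspaces of complex conjugation on $T_f^*$. The de Rham class $\omega_f$ of $f$ defines periods by
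\[
\omega_f=(2\pi i)^{k-1}(\Omega_f^+\gamma^++\Omega_f^-\gamma^-).
\]
Put $A_f=\ad^0T_f(1)$. Trivializing the determinant by $\gamma^+\wedge\gamma^-$, we view $\omega_f^{\otimes2}$ as a basis of the line $\Fil^0D_\dR(A_f)$. Up to a unit, $\omega_f^{\otimes2}/\Omega_f^+\Omega_f^-$ is independent of all choices.

Let $S$ be a finite set of primes containing $p$ and the primes dividing the level. Let $\Lambda_S$ be the completed group ring over $\cO$ of the maximal abelian pro-$p$ extension of $\bQ$ unramified outside $S$. Let $\Lambda$ be its quotient attached to the cyclotomic $\Zp$-extension. Write $\HH^i_S$ for Galois cohomology with ramification restricted to $S$. The cohomology of $A_f\otimes\Lambda_S$ is computed by a complex $\Lambda_S^{a+1}\to\Lambda_S^a$. We call a class in $\HH^1_S$ \emph{basic} if it is a unit times the vector of signed maximal minors. Equivalently, it comes from a basis of the determinant of the complex.

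\begin{THM}\label{thmA}
Assume \eqref{SS}. There is a basic class $z_f\in\HH^1_S(A_f\otimes\Lambda_S)$ such that
\begin{equation}\label{eq:interp}
\exp^*\bigl(z_f(\chi)\bigr)=\frac{L_S(\ad f\otimes\chi,0)}{(2\pi i)^{k-1}\Omega_f^+\Omega_f^-}\cdot\omega_f^{\otimes2}
\end{equation}
for every finite order character $\chi$ of $\Lambda_S$ that is non-trivial on the decomposition group of each prime in $S$. In particular, $\HH^2_S(A_f\otimes\Lambda)$ is a torsion $\Lambda$-module and
\[
\cha_\Lambda\HH^2_S(A_f\otimes\Lambda)=\cha_\Lambda\bigl(\HH^1_S(A_f\otimes\Lambda)/\Lambda z_f\bigr).
\]
\end{THM}

Only finitely many characters are excluded from \eqref{eq:interp}, and the others determine $z_f$. When the right side of \eqref{eq:interp} is non-zero, the index of $z_f(\chi)$ in $\HH^1_S(A_f\otimes\chi)$ equals the order of $\HH^2_S(A_f\otimes\chi)$. This is the $p$-part of the Tamagawa number conjecture for $L(\ad f\otimes\chi,0)$.

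The classes $z_f$ satisfy congruences as $f$ varies. Let $\TT$ be the universal deformation of $\bar\rho$ unramified outside $S$, with no condition at $p$.

\begin{THM}\label{thmB}
Assume \eqref{SS}. There is a basic class in $\HH^1_S(\ad^0\TT(1)\widehat\otimes\Lambda_S)$ whose specialization at every newform $f$ of weight at least $2$ is $z_f$, up to a constant in $\overline{\bZ}_p^\times$.
\end{THM}

For $\TT$ itself, universal zeta elements were constructed by Nakamura \cite{Nak} and by Colmez and Wang \cite{CW}.

Both theorems follow from a main conjecture for Rankin--Selberg products of congruent forms. Suppose $S\ne\{p\}$. Let $\TT_1$ and $\TT_2$ be the universal deformations of $\bar\rho$ and $\bar\rho^*(1)$. Put $\WW=\TT_1\widehat\otimes\TT_2\widehat\otimes\Lambda_S$, and let $\cR$ be its ring of coefficients. By local duality, a class $\lambda\in\HH^1(\Qp,\WW^*(1))$ imposes one linear condition on the global cohomology of $\WW$. The resulting Selmer complex has a basic class $\ZZ(\lambda)$, which depends linearly on $\lambda$.

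\begin{THM}[= Theorems \ref{thm:B}, \ref{thm:div} and \ref{thm:unit}]\label{thmC}
Assume \eqref{SS}. The Beilinson--Flach classes of the classical points of $\cR$ are interpolated by an $\cR$-linear map
\[
\BB\colon\HH^1(\Qp,\WW^*(1))\longrightarrow\HH^1_S(\WW),
\]
and $\BB=\Theta\cdot\ZZ$ for some $\Theta\in\cR^\times$.
\end{THM}

To construct $\BB$, we push Siegel units into the completed cohomology of a product of modular curves, following the construction of \cite{LLZ}. This attaches a global class to each suitable test vector at $p$. We then show that the test vectors, modulo $U_p-1$, form exactly the group $\HH^1(\Qp,\WW^*(1))$. This relies on Colmez's description of the $p$-adic Langlands correspondence \cite{Col} and on local-global compatibility \cite{Eme,CW}. The infinite fern shows that $\BB$ is alternating; compare \cite{BLLV} for a single pair of non-ordinary forms.

The divisibility of $\BB$ by $\ZZ$ is proved by deforming along tame characters until the Bockstein matrix becomes generic. A method of this kind was developed over Iwasawa algebras by Xu \cite{Xu}, who traces it to a manuscript of OpenAI and to work of Fan and Wan. We prove the version that we need.

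On the diagonal, the trace of a Beilinson--Flach class is a cyclotomic unit times an adjoint $L$-value. This observation is due to Dasgupta \cite{Das}; see also \cite{AL}. Since $\cR$ is local, it remains to check that $\Theta$ is a unit at one point. We do so with the congruence ideal of a base change to a cyclic field of degree $p$. The inequality used there is the easier half of an integral period relation, in the spirit of \cite{TU}.

We do not treat residual representations that are reducible at $p$, so our results are disjoint from the ordinary case. Nor do we treat twists by characters of order prime to $p$.

Section \ref{sec:2} constructs $\BB$ and establishes its properties. Section \ref{sec:3} proves the three theorems. Appendix \ref{app} contains the facts on basic classes and the tame deformation argument.

\subsection*{Notations}
We write $S=\Sigma\sqcup\{p\}$, and $G_S$ for the Galois group of the maximal extension of $\bQ$ unramified outside $S$ and $\infty$. A subscript $S$ or $\Sigma$ on an $L$-function means that these Euler factors are removed. Dirichlet characters are viewed as Galois characters through arithmetic Frobenius elements. We put $V'=V^*(1)$. De Rham spaces are taken over $\Qpb$, so they are unchanged by finite order twists. The symbol $\doteq$ means equality up to a $p$-adic unit, and $\ord$ is the normalized valuation of $\cO$. We enlarge $\cO$ without comment. Until \S\ref{sec:end} we assume $\Sigma\neq\emptyset$.

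\section{Construction of a universal Beilinson--Flach map}\label{sec:2}

\subsection{Completed cohomology}
Let $R_1$ and $R_2$ be the rings of coefficients of $\TT_1$ and $\TT_2$. A point of $R_i$ is \emph{classical} if it is a Tate twist of some $T_f$. We use the following facts \cite{Boc,All}, \cite[\S7.3]{Eme}. The ring $R_i$ is a reduced $\cO$-flat complete intersection of dimension $4$, and it coincides with the big Hecke algebra. The classical points for which $f$ has level prime to $p$ and distinct Frobenius eigenvalues at $p$ are Zariski dense.

Let $H=\Gal(\Qpb/\Qp(\mu_{p^\infty}))$ and $\Gamma=G_\Qp/H=\bZ_p^\times$. Let $\tA=W(\bC_p^\flat)$, and let $\tA^{++}$ be the Witt vectors of the maximal ideal of the valuation ring of $\bC_p^\flat$. For a representation $V$ of $G_\Qp$ on a finitely generated $\cO$-module, put
\[
D(V)=(\tA\otimes V)^H,\qquad D^+(V)=(\tA^{++}\otimes V)^H,\qquad K(V)=D(V)/D^+(V).
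\]
By almost purity, $\tA\otimes V$ and $\tA^{++}\otimes V$ have no higher $H$-cohomology. The three functors are therefore exact.

The mirabolic group $P=\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)\subset\GL_2(\Qp)$ acts on them. The matrix $u^b=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by $[\varepsilon^b]$, where $\varepsilon=(e^{2\pi i/p^n})_n$. The matrix $\diag(p,1)$ acts by $\varphi$, and $\diag(\bZ_p^\times,1)$ acts through $\Gamma$. Put $P_0=P\cap\GL_2(\Zp)$ and $t=\log[\varepsilon]$. If $V$ is a lattice, a vector $v\in K(V)[1/p]$ killed by a power of some $u^{p^n}-1$ has a polar part
\[
\pol(v)\in V\otimes B_\dR/B_\dR^+ .
\]

We use the canonical models of \cite{LLZ}. Let $\bH_i$ be the completed homology of modular curves of tame level $U_1(N)$, localized at the maximal ideal of $R_i$. Here $N$ is a large enough power of $\prod_{\ell\in\Sigma}\ell$. A vector of completed cohomology is \emph{depleted} if it is killed by $U_\ell$ for all $\ell\in\Sigma$. In the Kirillov model at $\ell$, such a vector is a multiple of the characteristic function of $\bZ_\ell^\times$.

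\begin{theorem}[Colmez, Emerton, Colmez--Wang]\label{thm:LG}
The quotient of $\bH_i$ dual to the depleted vectors has the form $\TT_i\otimes_{R_i}M_i$, where $M_i$ is a compact $R_i[\GL_2(\Qp)]$-module with the following properties.
\begin{enumerate}
\item For a specialization $T$ of $\TT_i$ over a finite $\cO$-algebra $B$, the representation $\Pi(T)=\Hom^{\mathrm{cts}}_{R_i}(M_i,B)$ is isomorphic to $K(T')$ as a representation of $P$, functorially in $B$.
\item At a classical point attached to $f$, the locally algebraic vectors of $\Pi(T)[1/p]$ form a twist of $\pi_{f,p}\otimes\Sym^{k-2}$. A vector of $\pi_{f,p}$ is an embedding of $V_f$ in the cohomology of a modular curve. Identify it with the Kirillov function $\phi$ of the image of $\omega_f$, so that $\phi(1)$ is the coefficient of $q$. Let $c_0,\dots,c_{k-2}$ be the basis of the algebraic factor such that $c_r$ takes the value $z^r$ on $(X-zY)^{k-2}$. Then
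\[
\pol(\phi\otimes c_r)\doteq\phi(1)\,r!\;t^{-1-r}\eta_f ,
\]
with a unit independent of $\phi$ and $r$. Here $\eta_f\in D_\dR(V_f)/\Fil^1$ is defined by $\eta_f\wedge\omega_f=t^{k-1}\gamma^+\wedge\gamma^-$.
\end{enumerate}
\end{theorem}

\begin{proof}
The factorization is \cite[Thm.~6.2.13]{Eme}, and (1) is \cite[Cor.~II.2.9]{Col}, as $\bar\rho$ is irreducible at $p$. We normalize it as in \cite[Th.~0.2 and Rem.~0.3(i)]{CW}. Then (2) combines Colmez's Kirillov model \cite[\S VI.5]{Col} with the compatibility at classical points in \cite[(0.9)]{CW}. This is the normalization for which the modular symbol $(0,\infty)$ gives Kato's class \cite[Th.~0.10]{CW}. The Galois action in \cite{CW} differs from ours by the action of the center, which accounts for $T'$ in place of $T$.
\end{proof}

\subsection{Test vectors and local cohomology}
Let $S'=\Sigma'\sqcup\{p\}$ contain $S$. In this section we put
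\[
\cR=\cR_{S'}=R_1\widehat\otimes R_2\widehat\otimes\Lambda_{S'},\qquad\WW=\TT_1\otimes\TT_2\otimes\chi,
\]
where $\chi$ is the tautological character. The rings $R_i$ do not change with $S'$. The residual representation is $\overline W=\ad\bar\rho(1)$. By \eqref{SS} it has no invariants under inertia at $p$. Hence $\HH^2(\Qp,\overline W')=0$, and $\HH^1(\Qp,\WW')$ commutes with base change. Likewise $\RG(G_{S'},\WW)$ is represented by a complex $\cR^{a+2}\to\cR^a$ in degrees $1$ and $2$.

For a specialization $(T_1,T_2,\chi)$ over a finite $\cO$-algebra $B$, put
\[
\Pi_B=\Pi(T_1)\widehat\otimes_B\Pi(T_2)\otimes(\chi_{\mathbb A}\circ\det),
\]
where $\chi_{\mathbb A}$ is the idele class character of $\chi$. The operator $U_p=\sum_{b=0}^{p-1}u^b\varphi$, formed with the diagonal action of $P$, preserves $\Pi_B^{P_0}$. The Gauss sum
\[
\mathfrak g=\prod_{\ell\in\Sigma'}\sum_{a\in\bF_\ell^\times}\chi_\ell(a)^{-1}e^{2\pi ia/\ell}
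\]
is a unit, since it is congruent to $\pm1$. Multiplication by $\mathfrak g$ identifies $K(T_2')\otimes(\chi_{\mathbb A}\circ\det)$ with $K(T_2'\otimes\chi^{-1})$.

\begin{proposition}\label{prop:lambda}
For Artinian $B$ there is an isomorphism, functorial in $B$,
\[
\lambda\colon\Pi_B^{P_0}/(U_p-1)\xrightarrow{\ \sim\ }\HH^1(\Qp,W_B').
\]
\end{proposition}

\begin{proof}
Put $V_1=T_1'$ and $V_2=T_2'\otimes\chi^{-1}$, so that $W'=V_1\otimes V_2(-1)$. Write $D_i,D_i^+,K_i$ for the associated modules. They are flat over $B$ by exactness. After applying $\diag(-1,1)$ to the second factor, the diagonal action of $u$ becomes $\upsilon=u\otimes u^{-1}$.

The operator $u-1$ is invertible on $D_1$ and locally nilpotent on $K_2$. Hence $\upsilon-1$ is bijective on $D_1\otimes K_2$. The snake lemma gives
\begin{equation}\label{eq:snake}
(K_1\otimes_BK_2)^{\upsilon=1}\xrightarrow{\ \sim\ }D_1^+\otimes_{B[u^{\pm1}]}K_2,\qquad v\mapsto(\upsilon-1)\tilde v,
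\end{equation}
where $\tilde v\in D_1\otimes K_2$ lifts $v$. The same holds for $u^{1/p^n}$. As $n$ grows, the trace maps on the left correspond to the projections on the right. Through $\varphi^n$, the direct limit on the left is the localization of $(K_1\otimes K_2)^{\upsilon=1}$ at $U_p$.

The limit on the right is the tensor product of $D_1^+$ and $K_2$ over $B[u^{\pm1/p^\infty}]$. Multiplication maps it isomorphically onto $K(V_1\otimes V_2)$. Indeed, by flatness we may assume that $B$ is a field. The completion of $\bF_p[u^{\pm1/p^\infty}]$ at $u-1$ is the valuation ring of the tilt of $\Qp(\mu_{p^\infty})^\wedge$. After the faithfully flat extension to the valuation ring of $\bC_p^\flat$, almost purity identifies $D^+(V)$ with $\tA^{++}\otimes V$, and the claim is clear.

An element $a\in\Gamma$ carries $\upsilon-1$ to $\upsilon^a-1$. This multiplies \eqref{eq:snake} by $a$, and introduces a Tate twist by $-1$. We obtain a map
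\[
m\colon\Pi_B^{P_0}\longrightarrow K(W')^\Gamma,\qquad m\circ U_p=\varphi\circ m,
\]
which becomes bijective after inverting $U_p$. It therefore identifies the cokernels of $U_p-1$ and $\varphi-1$.

The operator $\varphi-1$ is bijective on $\tA^{++}$, and surjective on $\tA$ with kernel $\Zp$. Applying it to $W'\otimes\tA/\tA^{++}$ and taking cohomology gives
\[
0\to K(W')^\Gamma/(\varphi-1)\xrightarrow{\ \partial\ }\HH^1(\Qp,W')\to\HH^1(\Gamma,K(W')).
\]
We claim that the last group vanishes. It is enough to treat $\overline W'$. The module $K(\overline W')$ is the union of the images of the $\varphi^{-n}\mathbf D(\overline W')$, where $\mathbf D$ denotes the usual $(\varphi,\Gamma)$-module. By the residue pairing, a $\Gamma$-invariant linear form on it gives a sequence of elements of $\mathbf D(\overline W)^\Gamma$. This last space is finite and stable under $\varphi$, so it defines a subrepresentation of $\overline W$ on which inertia acts trivially. It is therefore zero, and the claim follows. We put $\lambda=\partial\circ m$.
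\end{proof}

By passage to the limit, $\lambda$ is also defined at characteristic zero points. Call a point $\nu$ of $\cR$ \emph{geometric} if $T_1$ and $T_2$ are classical, $\chi$ is a Tate twist of a finite order character $\chi_0$, and
\[
W_\nu=T_{f_1}\otimes T_{f_2}(-j)\otimes\chi_0\qquad\text{with}\quad0\le j\le\min(k_1,k_2)-2 .
\]
Then $D_\dR(W'_\nu)/\Fil^0$ is a line, with basis $\eta_\nu=t^{-1-j}\eta_{f_1}\otimes\eta_{f_2}$. The algebraic factor of $\Pi_\nu$ contains the $P$-invariant vector
\[
c=\sum_{r+s=j}(-1)^s\binom jr\,c_r\otimes c_s .
\]
We view a vector $\phi$ of the smooth factor as a function on $(\bQ_p^\times)^2$, with the smooth twisting character absorbed in the second variable.

\begin{proposition}\label{prop:exp}
Let $\nu$ be geometric, and let $\phi$ be $P_0$-invariant and compactly supported. Then
\[
\lambda(\phi\otimes c)\doteq j!\;\mathfrak g\;I(\phi)\exp(\eta_\nu),\qquad I(\phi)=\sum_{i\in\bZ}p^i\phi(p^i,-p^i).
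\]
The unit does not depend on $\phi$ or $\chi_0$.
\end{proposition}

\begin{proof}
Put $\mu=m(\phi\otimes c)$. For large $n$, the element $\xi=\bigl((u^{p^n}-1)/(u^{p^{-n}}-1)\bigr)^n$ kills $\phi\otimes c$ in each variable separately. So it kills $\mu$.

We first compute polar parts. On them $\upsilon$ acts by $e^{t_1-t_2}$. By Theorem \ref{thm:LG}(2), the vector $c$ contributes $j!\sum_{r+s=j}t_1^{-1-r}t_2^{-1-s}$. We have
\[
(t_1-t_2)\sum_{r+s=j}t_1^{-1-r}t_2^{-1-s}=t_2^{-1-j}-t_1^{-1-j},
\]
and the last term has no pole in $t_2$. Multiplying the two factors thus leaves $t^{-1-j}$. The element $\varphi^i\mu$ is obtained in the same way from $\varphi^i(\phi\otimes c)$ and $\upsilon^{p^i}$. Hence
\[
\pol(\varphi^i\mu)\doteq j!\;\mathfrak g\;p^i\phi(p^i,-p^i)\,\eta_\nu .
\]

It remains to show that $\partial\mu=\pm\exp\bigl(\sum_i\pol(\varphi^i\mu)\bigr)$. Lift $\mu$ to $\tilde\mu\in\xi^{-1}\tA^{++}\otimes W'[1/p]$. This element is overconvergent, so $\tilde\mu=(\varphi-1)y$ with $y$ overconvergent. The series $y'=-\sum_{i\ge0}\varphi^i\tilde\mu$ is a second solution. It converges to a meromorphic function on the space whose quotient by $\varphi$ is the Fargues--Fontaine curve. Thus $b=y-y'$ is $\varphi$-invariant, and lies in $B_{\mathrm{cris}}^{\varphi=1}\otimes W'$.

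For $g\in G_\Qp$, the element $(g-1)y'$ lies in $\tA^{++}\otimes W'[1/p]$. So $g\mapsto(g-1)b$ represents $\partial\mu$. Finally $b=\varphi^{-r}b$, and $\varphi^{-r}y$ has no pole for large $r$. The polar part of $b$ is therefore $\sum_i\pol(\varphi^i\mu)$. The definition of $\exp$ gives the result.
\end{proof}

There is always a $\phi$ with $I(\phi)\ne0$, for example the characteristic function of $\{(a,b):a\in p^{-1}\bZ_p^\times,\ a+b\in\Zp\}$.

\subsection{Beilinson--Flach classes}
Fix a subset $J\subseteq\Sigma$ and a large integer $e$. For $\ell\in\Sigma'\setminus J$, let $\Phi_\ell$ be the characteristic function of $(0,1)+\ell^e\bZ_\ell^2$. For $\ell\in J$, let $\Phi_\ell$ be the symplectic Fourier transform of that function. Let $\Phi_p$ be the characteristic function of $(0,1)+p^n\bZ_p^2$. Only $J=\emptyset$ appears in the final results, and we then omit $J$ from the notation.

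Let $Y_n$ be the open modular curve with full level $p^n$ whose level at each $\ell\in\Sigma'$ consists of the matrices that are upper unipotent modulo $\ell^e$. Let $X_n$ be the open curve with full level $p^n$ and tame level $U_1(N\prod_{w\in S'\setminus S}w^2)$. Put $M=p^n\prod_{\ell\in\Sigma'}\ell$. The natural projection, the translation by $\prod_\ell\left(\begin{smallmatrix}1&1/\ell\\0&1\end{smallmatrix}\right)_\ell$ and the Weil pairing define a finite map
\[
Y_n/P_0\longrightarrow\bigl(X_n\times X_n\times\Spec\bQ(\mu_M)\bigr)/P_0 .
\]

The source carries the Siegel unit ${}_dg_\Phi$ \cite[\S7.1]{LSZ}. We take the auxiliary integer $d$ prime to $6M$ and congruent to $2$ modulo $p$. Push forward the Kummer class of this unit, localize at the two maximal ideals, and deplete at the primes of $S'\setminus S$ by the usual degeneracy maps. The localized geometric cohomology of the target is concentrated in degree two, and Siegel units are norm compatible in $n$. The Hochschild--Serre spectral sequence therefore gives a class in
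\[
\HH^1_{S'}\bigl((\bH_1\widehat\otimes\bH_2\widehat\otimes\Lambda_{S'})_{P_0}\bigr).
\]
The smoothing factor attached to $d$ is congruent to $d^2-1$ modulo the maximal ideal of $\cR$. It is a unit, and we divide by it. By Theorem \ref{thm:LG} we obtain maps, functorial in $B$,
\[
\BF^J\colon\Pi_B^{P_0}\longrightarrow\HH^1_{S'}(W_B).
\]

Call a geometric point \emph{good} if $f_1$, $f_2$ and $\chi_0$ have level prime to $p$, each $f_i$ has distinct Frobenius eigenvalues at $p$, and $k_1+k_2-4-2j>0$. Moving in Coleman families, we see that good points are Zariski dense. Put
\[
E_\ell=L_\ell(W',0)^{-1},\qquad E_\ell'=L_\ell(W,0)^{-1}.
\]
At an unramified prime, $E_\ell=\det(1-\ell^{-1}\mathrm{Fr}_\ell\mid W)$.

\begin{proposition}\label{prop:RE}
At a geometric point $\nu$, the class $\BF^J(\phi\otimes c)$ is a Rankin--Eisenstein class. In particular it lies in $\HH^1_g$ at $p$. If $\nu$ is good, all Rankin--Eisenstein classes of $W_\nu$ are multiples of a single class $b_\nu$, and
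\begin{equation}\label{eq:mult}
\BF^J(\phi\otimes c)=I(\phi)\,E_p\prod_{\ell\in\Sigma'\setminus J}g_\ell E_\ell\prod_{\ell\in J}g_\ell\,\epsilon_\ell^{-1}E'_\ell\cdot b_\nu .
\end{equation}
Here $\epsilon_\ell$ is the local constant of $W'_\nu$. Up to sign and a power of $\ell$, the factor $g_\ell$ is a Gauss sum modulo $\ell$ of a character of $p$-power order.
\end{proposition}

\begin{proof}
The vector $c$ generates a copy of $\Sym^{r}$, where $r=k_1+k_2-4-2j$. Pairing with $c$ amounts to taking the $r$-th moment of the system of Siegel units. By Kings' theorem this moment is the \'etale Eisenstein class \cite[\S4.4]{KLZ2}. This gives the first assertion, and the second is \cite[Prop.~3.3.3]{KLZ2}.

As the level varies, the Rankin--Eisenstein classes define an invariant trilinear map in a Schwartz function and two automorphic vectors. At each finite place, the space of such forms has dimension one \cite{HS,Sun}. It is spanned by the Rankin--Selberg zeta integral divided by the local $L$-factor.

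When $\Phi_v$ is concentrated near $(0,1)$, the zeta integral reduces to an integral of Kirillov functions over the torus. After division by the volume of the level group, this gives $I(\phi)$ at $p$. At $\ell\notin J$ it gives $\ell^{e-1}$ times a Gauss sum, because both vectors are depleted. At $\ell\in J$ the local functional equation reduces us to the same computation, divided by the $\gamma$-factor $\epsilon_\ell E_\ell/E'_\ell$.
\end{proof}

\begin{theorem}\label{thm:B}
There is a unique $\cR$-linear map $\BB^J=\BB^J_{S'}\colon\HH^1(\Qp,\WW')\to\HH^1_{S'}(\WW)$ such that $\BF^J=\BB^J\circ\lambda$ at every specialization.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lambda} and passage to the limit, it suffices to prove that $\BF^J\circ U_p=\BF^J$. At level $p^n$, the localized homology is projective over $\cO[\GL_2(\bZ/p^n)]$. So $(\bH_1\widehat\otimes\bH_2\widehat\otimes\Lambda_{S'})_{P_0}$ is an inverse limit of free $\cO$-modules of finite level. Their first cohomology groups are torsion-free, since $\overline W$ has no invariants. We may thus test the identity on smooth vectors in characteristic zero.

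On these vectors, $\BF^J$ is obtained from an invariant trilinear map by letting $\Phi_p/\mathrm{vol}(\Phi_p)$ shrink to the point $(0,1)$. An element $g\in P$ fixes that point and multiplies volumes by $|\det g|$. The resulting linear map is therefore $P$-equivariant for the character $|\det|$. Since $U_p$ is a sum of $p$ elements of determinant $p$, the identity follows.
\end{proof}

\subsection{Variation along the infinite fern}
A geometric point gives information on only one line in local cohomology, which generically has rank four. The next lemma shows that this is enough.

\begin{lemma}\label{lem:fern}
Let $q$ be a linear or quadratic form on $\HH^1(\Qp,\WW')$ with values in $\cR$. If $q(\exp\eta_\nu)=0$ at every good point $\nu$, then $q=0$.
\end{lemma}

\begin{proof}
Fix a good point $\nu$. The choices of Frobenius eigenvalues for $f_1$ and $f_2$ give four rank one submodules $\cF_1,\dots,\cF_4$ of the $(\varphi,\Gamma)$-module of $W'_\nu$ over the Robba ring. All refinements are non-critical, because the local representations are irreducible. Each $\cF_a$ is thus crystalline of Hodge--Tate weight $1+j$. Its Frobenius eigenvalue has complex absolute value greater than $1$. It follows that $\cF_a$ has cohomology only in degree one, and that $\HH^1(\cF_a)$ maps isomorphically onto the line spanned by $\exp\eta_\nu$.

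By \cite[\S6]{KPX}, $\cF_a$ extends over a neighborhood of $\nu$ in the product of two Coleman families and of the spaces of twists. A generator of its $\HH^1$ gives a section $\cL_a$ of $\HH^1(\Qp,\WW')$ over this neighborhood. The good points are Zariski dense there, and at each such point $\nu'$ the section is a multiple of $\exp\eta_{\nu'}$. Hence $q(\cL_a)=0$.

All four neighborhoods contain the line of cyclotomic twists of $\nu$. Let $\tau$ be a parameter of this line at $\nu$, and let $\mathcal H$ be the completion at $\nu$ of local cohomology along it. This is a free module of rank four, and we may assume that the $\cL_a$ are congruent modulo $\tau$. We claim that
\begin{equation}\label{eq:tau}
\tau\mathcal H\subseteq\langle\cL_1,\dots,\cL_4\rangle .
\end{equation}
Indeed, the quotient by $\bigoplus_a\cF_a$ is a torsion $(\varphi,\Gamma)$-module. Its cohomology is the $\Gamma$-cohomology of its stalk at a root of unity of large order \cite{Liu}. This stalk is a subquotient of $\Qp(\mu_{p^n})((t))\otimes D_{\mathrm{cris}}(W'_\nu)$, so $\Gamma$ acts semisimply on it. After the universal twist, its cohomology is killed by $\tau$. This proves \eqref{eq:tau}.

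If $q$ is linear, \eqref{eq:tau} shows that it vanishes at $\nu$. As $\cR$ is reduced, $q=0$.

Now let $q$ be quadratic, with bilinear form $\beta$. Then $\beta(\cL_a,\cL_b)=-q(\cL_a-\cL_b)$ is divisible by $\tau^2$. By \eqref{eq:tau}, $\beta(\cL_1,\mathcal H)$ is divisible by $\tau$. Hence $\beta(\exp\eta_\nu,\cdot)=0$ at every good point. The linear case, applied to each form $\beta(\cdot,\mu)$, gives $\beta=0$.
\end{proof}

\begin{proposition}\label{prop:props}
The maps $\BB^J_{S'}$ have the following properties.
\begin{enumerate}
\item For the local Tate pairing, $\langle\lambda,\BB^J_{S'}(\lambda)\rangle=0$ for every $\lambda$, after any base change.
\item The base change of $\BB^J_{S'}$ to $\cR_S$ is a unit times $\prod_{w\in S'\setminus S}E_w\cdot\BB^J_S$.
\item On each irreducible component of $\Spec\cR_S$, the map $\BB_S$ is a non-zero constant times $\prod_{\ell\in J}(\epsilon_\ell E_\ell/E'_\ell)\cdot\BB^J_S$. The local factors are those of the generic point.
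\item The map $\BB_S$ is non-zero on each irreducible component.
\end{enumerate}
\end{proposition}

\begin{proof}
By Propositions \ref{prop:exp} and \ref{prop:RE}, $\BB^J(\exp\eta_\nu)$ lies in $\HH^1_g$. It is thus orthogonal to $\exp\eta_\nu$, and (1) follows from the quadratic case of Lemma \ref{lem:fern}.

Assertions (2) and (3) follow from \eqref{eq:mult} and the linear case, applied to the coordinates of $\HH^1_{S'}(\WW)\subseteq\cR^{a+2}$. In (3), the generic local factors specialize correctly on a dense open subset of the component. We multiply by a function vanishing outside that subset before applying the lemma.

For (4), choose a good point lying on only the given component, and Coleman families through $f_1$ and $f_2\otimes\chi_0$. By \cite[Thms.~A and B]{LZ1}, their Rankin--Eisenstein classes are interpolated by a class whose regulator is the $p$-adic Rankin--Selberg $L$-function. This function is non-zero, as it interpolates values in the range of absolute convergence. So $b_\nu\ne0$ at some good point of the component with $k_1+k_2-4-2j\ge3$. At such a point the $E_v$ are non-zero by temperedness. We conclude by \eqref{eq:mult}.
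\end{proof}

\section{The main conjecture}\label{sec:3}

\subsection{One divisibility}
From now on $\cR=\cR_S$ and $\BB=\BB_S$. Fix a complex $\cR^{a+2}\to\cR^a$ representing $\RG(G_S,\WW)$. By local duality, a class $\lambda\in\HH^1(\Qp,\WW')$ adds one row to its matrix. Let $\ZZ(\lambda)\in\HH^1_S(\WW)$ be the resulting vector of signed maximal minors.

\begin{theorem}\label{thm:div}
There exists $\Theta=\Theta_S\in\cR$ such that $\BB=\Theta\cdot\ZZ$.
\end{theorem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_n$ generate $\HH^1(\Qp,\WW')$. Put $\cA=\cR[[X_1,\dots,X_n]]$ and $\lambda=\sum X_i\lambda_i$. The ring $\cA$ is reduced and Cohen--Macaulay. It is a power series ring over
\[
\cR_0=R_1\widehat\otimes R_2\otimes\cO[\Delta_S],
\]
where $\Delta_S$ is the $p$-part of $\prod_{\ell\in\Sigma}\bF_\ell^\times$. We claim that
\begin{equation}\label{eq:local}
\BB(\lambda)\in\cA_\gp\cdot\ZZ(\lambda)\qquad\text{for every prime $\gp$ of height one.}
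\end{equation}

Let $\kk$ be the residue field of $\gp$, and let $\gp_0=\gp\cap\cR_0$. Let $J$ be the set of $\ell\in\Sigma$ with $\HH^2(\bQ_\ell,W_\kk)\ne0$. The class $\lambda$ is non-zero over $\kk$, since its zero locus has codimension at least four. The locus where $T_1$ and $T_2^*$ are twists of each other has dimension $5$ in $\Spec R_1\widehat\otimes R_2$, which has dimension $7$. So they are not twists of each other over $\overline\kk$. We distinguish two cases.

Suppose that $\gp_0$ has height one. Then $\gp=\gp_0\cA$, and the cyclotomic variable is generic. Hence $\HH^2(\bQ_v,W_\kk)=0$ for all $v\in S$, and $J=\emptyset$.

Suppose that $\gp_0$ is minimal. Then $\cA_\gp$ is a discrete valuation ring containing the residue field of $\gp_0$. The component of $\gp_0$ contains pairs of forms of different weights. So $T_1$ and $T_2^*$ are not twists of each other on $G_\Qp$, and $\HH^2(\Qp,W_\kk)=0$.

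In this second case, let $\ell\in J$. The prime $\gp$ comes from a divisor of $\Spec\cR$ that is finite over the component of $\gp_0$. This divisor has a point above a pair of classical points. By purity, no unramified twist of their tensor product has both $\HH^0$ and $\HH^2$ non-zero at $\ell$. Hence $\HH^0(\bQ_\ell,W_\kk)=0$. Over $\cA_\gp$, the complex $\RG(\bQ_\ell,W)$ is therefore given by a square matrix in degrees $1$ and $2$. Computing it through inertia cohomology shows that its determinant is a unit times $E_\ell/E_\ell'$. Moreover, $\epsilon_\ell$ is a unit of $\cA_\gp$.

In both cases, consider the Selmer complex $C$ with the following local conditions: orthogonality to $\lambda$ at $p$, the zero condition at $J$, and no condition at $\Sigma\setminus J$. We have checked the hypotheses of \S\ref{sec:tame}. Choose $h\notin\gp$ killing $\HH^1(\bQ_\ell,W_\cA)$ for all $\ell\in J$. By Proposition \ref{prop:props}(1) and (2), the classes $h\BB^J_{S'}(\lambda)$ satisfy the hypothesis of Proposition \ref{prop:tame}. So $\BB^J(\lambda)$ is a multiple of the basic class of $C_\gp$. Now multiply by $\prod_{\ell\in J}E_\ell/E'_\ell$. By Proposition \ref{prop:props}(3) and property (B2) of \S\ref{sec:basic}, we obtain \eqref{eq:local}.

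By \eqref{eq:local} and Proposition \ref{prop:props}(4), $\ZZ(\lambda)$ is non-zero on every component. The ratio $\BB(\lambda)/\ZZ(\lambda)$ is thus a well-defined element of the total ring of fractions of $\cA$. It is regular in codimension one, so it lies in $\cA$. Comparing the terms of degree one in the $X_i$, we may take for $\Theta$ its constant term.
\end{proof}

\subsection{Restriction to the diagonal}
The \emph{diagonal} is the locus $T_2=T_1'$, with ring $R_1\widehat\otimes\Lambda_S$. On it,
\[
\WW=\bigl(\ad^0\TT(1)\otimes\chi\bigr)\oplus\chi(1).
\]
Write $\tr$ for the projection to the second summand. Let $\mathbf c\in\HH^1_S(\Lambda_S(1))$ be the class of the cyclotomic units $1-e^{2\pi i/M}$, where $M=p^n\prod_{\ell\in\Sigma}\ell$. It is basic by the equivariant main conjecture of Burns and Greither \cite[Thm.~6.1]{BG}. By (B3) of \S\ref{sec:basic}, there is a basic class $\mathbf z$ for the first summand such that
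\begin{equation}\label{eq:diag}
\tr\BB(\lambda)=\Theta\cdot\langle\lambda,\mathbf z\rangle\cdot\mathbf c
\end{equation}
on the diagonal.

A newform $f$ and a finite order character $\chi$ give a geometric point $\nu=(T_f,T_f',\chi)$. Here $f_2=\bar f$ and $j=k-2$.

\begin{proposition}\label{prop:trace}
Suppose that $\chi$ is non-trivial on the decomposition group of each prime in $S$. For $P_0$-invariant and compactly supported $\phi$,
\[
\tr\BF(\phi\otimes c)\doteq(k-2)!\;\mathfrak g\;I(\phi)\,\frac{L_S(\ad f\otimes\chi,0)}{\pi^{k-1}\Omega_f^+\Omega_f^-}\cdot\mathbf c(\chi),
\]
with a unit independent of $\phi$ and $\chi$.
\end{proposition}

\begin{proof}
We follow \cite{Das,AL}. Since $j=k-2$, the Rankin--Eisenstein class is formed from the Siegel unit $g_\Phi$ itself. It comes from the motivic cohomology of a product of two smooth projective Kuga--Sato varieties over $\bQ(\mu_M)$ \cite[\S\S7--8]{BC}. The linear form defined by $\phi$ and $\tr$ is the pairing with a linear combination of Hecke correspondences. Intersecting with them gives an element $b\in\bQ(\mu_M)^\times\otimes\Qpb$, whose Kummer class is $\tr\BF(\phi\otimes c)$.

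This element is an $S$-unit and lies in the eigenspace attached to $\chi$. By the hypothesis on $\chi$, that eigenspace is the line spanned by $\mathbf c(\chi)$. We can therefore find the ratio of $b$ to $\mathbf c(\chi)$ by applying $\log|\cdot|$, extended linearly. We have $\log|\mathbf c(\chi)|\doteq L_S'(\chi,0)$.

For a cusp form $h$, put $\delta(h)=h(z)(X-zY)^{k-2}dz$, and let $\delta^c(h)$ be its image under the real Frobenius. The trace is the tensor $\gamma^+\otimes\gamma^--\gamma^-\otimes\gamma^+$. If $\phi$ corresponds to $\sum h_1\otimes h_2$, the class of our correspondence is thus, up to sign,
\[
\frac1{2\Omega_f^+\Omega_f^-}\sum\bigl(\delta(h_1)\otimes\delta^c(h_2)\pm\delta^c(h_1)\otimes\delta(h_2)\bigr).
\]
The number $\log|b|$ is the pairing of this class with the Beilinson regulator. That pairing is integration against $\log|g_\Phi|$ over $Y_n/P_0$; see \cite[\S6.2]{KLZ1}. The two terms contribute equally because $\chi$ is even. Hence
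\[
\log|b|\doteq\frac1{\Omega_f^+\Omega_f^-}\sum\int\log|g_\Phi|\;h_1(z)h_2(-\bar z)\,y^{k-2}dx\,dy .
\]

By Kronecker's limit formula, $-2\log|g_\Phi|$ is the derivative at $s=0$ of the Eisenstein series attached to $\Phi$. We unfold, and evaluate the local integrals as in Proposition \ref{prop:RE}. Up to a unit, the sum of integrals is
\[
(k-2)!\;\pi^{1-k}\,\mathfrak g\;I(\phi)\,\frac d{ds}\Big|_{s=0}L_S(\ad f\otimes\chi,s)L_S(\chi,s).
\]
Since $L_S(\chi,0)=0$, the formula follows.
\end{proof}

Take $\lambda=\lambda(\phi\otimes c)$ in \eqref{eq:diag}, with $I(\phi)\ne0$, and apply Propositions \ref{prop:exp} and \ref{prop:trace}. The factor $(k-2)!\,\mathfrak g\,I(\phi)$ cancels. Since $\eta_\nu$ is dual to $\omega_f^{\otimes2}$, we obtain
\begin{equation}\label{eq:rec}
\Theta(\nu)\cdot\exp^*\bigl(\mathbf z(\nu)\bigr)\doteq\frac{L_S(\ad f\otimes\chi,0)}{(2\pi i)^{k-1}\Omega_f^+\Omega_f^-}\cdot\omega_f^{\otimes2},
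\end{equation}
with a unit independent of $\chi$. The right side is non-zero for almost all $\chi$, by the functional equation and the non-vanishing at $s=1$.

\begin{lemma}\label{lem:S}
If $S\subseteq S_1$, then $\Theta_S$ is a unit if and only if $\Theta_{S_1}$ is a unit.
\end{lemma}

\begin{proof}
Here the deformation rings for $\Theta_{S_1}$ are formed with $S_1$. Specialize both elements to $\Lambda$ at a newform $f$ of level supported on $S$. Passing from $S$ to $S_1$ multiplies the $L$-value by Euler factors. By (B2), it multiplies the basic class by the same factors, up to a unit. By \eqref{eq:rec}, the two specializations differ by a unit of $\Lambda$. All the rings are local, so the lemma follows.
\end{proof}

\subsection{Congruence ideals after base change}\label{sec:bc}
Twisting $T_1$ and $T_2$ by inverse powers of the Teichm\"uller character changes nothing in the construction. We may thus assume that $\bar\rho$ has Serre weight $k$ with $2\le k\le(p+3)/2$. In particular $k\le p-2$.

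Ramakrishna's theorem \cite[Thm.~1]{Ram}, with the Fontaine--Laffaille condition at $p$, gives a lift of $\bar\rho$ to the ring of Witt vectors of its field of coefficients. This lift comes from a newform $f$ of weight $k$ and level prime to $p$ \cite[\S3]{DFG}. We fix this $f$ until the end of the proof of Theorem \ref{thm:unit}. We take for $T_f^*$ the lattice cut out by integral cohomology.

At any prime, the Frobenius eigenvalues in the Euler factor of $\ad f$ have degree at most two over an unramified extension of $\Qp$. Consequently:
\begin{equation}\label{eq:noroot}
\text{none of these eigenvalues is a primitive $p$-th root of unity.}
\end{equation}

By Lemma \ref{lem:S} we are free to enlarge $\Sigma$. Let $\Sigma_0$ contain the original set and the primes dividing the level of $f$.

\begin{lemma}\label{lem:aux}
There exist distinct primes $\ell_0,\ell_1\notin\Sigma_0\cup\{p\}$, and non-trivial characters $\xi^\pm$ modulo $\ell_1$ of opposite parity, with the following properties. We have $\ell_0\equiv1\pmod p$. Every prime of $\Sigma_0\cup\{p,\ell_1\}$ is inert in the subfield $F\subset\bQ(\mu_{\ell_0})$ of degree $p$. For $\Sigma=\Sigma_0\cup\{\ell_0,\ell_1\}$ and every character $\psi$ of $\Gal(F/\bQ)$,
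\[
L_\Sigma(f,\xi^+\psi,1)\,L_\Sigma(f,\xi^-\psi,1)\doteq\pi^2\Omega_f^+\Omega_f^- .
\]
\end{lemma}

\begin{proof}
The choice of $\ell_1$ follows an argument of Stevens \cite{Ste}. Let $h$ be the $\Sigma_0$-depletion of $f$, of level $N_0$. Let $\kappa^\pm$ be the reductions of the two modular symbols $(\int h\,dz)^\pm/\Omega_f^\pm$. They are invariant under $\Gamma_1(N_0p)$. They are non-zero by Ihara's lemma \cite[\S3]{DFG} and \cite[\S3]{AS}.

As they are not Eisenstein, the homomorphisms $g\mapsto\kappa^\pm\{0,g0\}$ are non-zero on $\Gamma(N_0p)$. Choose $g=\left(\begin{smallmatrix}*&b\\ *&d\end{smallmatrix}\right)$ outside both kernels. Left multiplication by a lower unipotent matrix changes $d$ by a multiple of $N_0pb$. So we may assume that $\ell_1=-d$ is a large prime, congruent to $-1$ modulo $N_0p$.

Now $\kappa^\pm\{0,b/d\}\ne0$, whereas $\kappa^\pm\{0,1/d\}=\kappa^\pm\{0,1\}=0$. The functions $a\mapsto\kappa^\pm\{\infty,a/\ell_1\}$ on $\bF_{\ell_1}^\times$ are therefore non-constant. Since $p\nmid\ell_1-1$, Birch's formula gives characters $\xi^\pm$ whose normalized $L_{\Sigma_0}$-values are units.

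The group $\bar\rho(G_{\bQ^{\mathrm{ab}}})$ is perfect and contains $-1$. Hence some $\sigma\in G_{\bQ^{\mathrm{ab}}}$ satisfies $\bar\rho(\sigma)=-1$ and moves $v^{1/p}$ for every $v\in\Sigma_0\cup\{p,\ell_1\}$. Choose $\ell_0$ with Frobenius close to $\sigma$. The Euler factors of $L(f,\xi^\pm,1)$ at $\ell_0$ are congruent to $4$. By Birch's formula again, the normalized $L_\Sigma$-values for the various $\psi$ are congruent up to units. They are thus all units.
\end{proof}

Fix $\Sigma$ and $F$ as in the lemma. For a character $\psi$ of $\Gal(F/\bQ)$, put $D_\psi=\ad^0T_f\otimes\psi^{-1}\otimes\Qp/\Zp$. Let $\Sel(\psi)\subseteq\HH^1_S(D_\psi)$ be the Selmer group with the Bloch--Kato condition at $p$ and no condition at $\Sigma$. Put
\[
\mathsf L(\psi)=\frac{L_\Sigma(\ad f\otimes\psi^{-1},1)}{\pi^{k+1}\Omega_f^+\Omega_f^-}.
\]
The theorem of Diamond, Flach and Guo \cite[\S\S2--3]{DFG} gives
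\begin{equation}\label{eq:DFG}
\len\Sel(1)=\ord\mathsf L(1).
\end{equation}

\begin{proposition}\label{prop:bc}
We have $\sum_\psi\ord\mathsf L(\psi)\le\sum_\psi\len\Sel(\psi)$.
\end{proposition}

\begin{proof}
Let $\pi_F$ be the base change to $F$ of the representation generated by $\bar f$. Consider holomorphic Hilbert modular forms of parallel weight $k$, with the central character of $\pi_F$ and a deep level supported above $\Sigma$. Let $\mathbb T$ be the Hecke algebra away from $S$, localized at the maximal ideal of $\pi_F$. Let $\eta$ generate the congruence ideal of $\pi_F$ in $\mathbb T$.

We first bound $\eta$ from above. The ring $\mathbb T$ is a quotient of the Fontaine--Laffaille deformation ring over $F$ with fixed determinant. By Wiles' inequality \cite[Appendix]{Wil}, $\ord\eta$ is at most the length of the corresponding Selmer group $\Sel_F$. The Fontaine--Laffaille condition can be checked over an unramified extension, and it agrees with the Bloch--Kato condition \cite[\S2]{DFG}. By inflation-restriction, the eigenspaces of $\Gal(F/\bQ)$ on $\Sel_F$ are therefore the groups $\Sel(\psi)$. If $\sigma$ generates this Galois group, then $\prod_\psi(\sigma-\psi(\sigma))$ kills $\Sel_F$. Hence
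\[
\ord\eta\le\len\Sel_F\le\sum_\psi\len\Sel(\psi).
\]

For the lower bound, let $e_F$ be the projector onto $\pi_F$. The Hecke operator $\eta e_F$ preserves integrality of Fourier coefficients. We apply it to a product $h=\mathcal E_1\mathcal E_{k-1}$ of two Eisenstein series. At places above $\Sigma$ we use self-dual additive measures, for which every ball has volume a $p$-adic unit.

Let $\mathcal E_1$ be the weight one series attached to the pair $(\xi^+,\xi^-)$. We take it normalized and spherical outside $\Sigma$, with Kirillov function the characteristic function of $1+\gp_v$ at each $v$ above $\Sigma$. Its Fourier coefficients are integral, and its constant terms at infinity vanish.

Let $\mathcal E_{k-1}$ be the holomorphic series of weight $k-1$ given by a Godement section at $s=(3-k)/2$. Its character is chosen so that $h$ has the right central character. At $v$ above $\Sigma$, its Schwartz function is the characteristic function of a small ball around $(0,1)$. Its non-constant coefficients are products of divisor sums and of finite character sums weighted by volumes of balls. Its constant terms are integral multiples of products of values $L(\theta,2-k)$, for Dirichlet characters $\theta$ of conductor prime to $p$. These values are integral because $k-1<p-1$. So $h$ is integral.

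Let $\phi_F\in\pi_F$ be holomorphic, normalized and spherical outside $\Sigma$, with the same Kirillov functions as $\mathcal E_1$ above $\Sigma$. Let $a$ be the integral over $\prod_v(1+\gp_v)$ of the adelic Fourier coefficient of $e_Fh$. Then $\eta a$ is integral. We compute $\langle e_Fh,\phi_F\rangle=\langle h,\phi_F\rangle$ for the Tamagawa measure in two ways. The expression of the Petersson product in Kirillov models, and the Rankin--Selberg unfolding, give respectively
\[
a\cdot\frac{L_\Sigma(\ad\pi_F,1)}{\pi^{kp}\,\zeta_{F,\Sigma}(2)}
\qquad\text{and}\qquad
\frac{\prod_\psi L_\Sigma(f,\xi^+\psi,1)L_\Sigma(f,\xi^-\psi,1)}{\pi^{p}\,\zeta_{F,\Sigma}(2)},
\]
up to units. Indeed, the local integrals above $\Sigma$ in the unfolding are volumes of balls. The remaining archimedean constants involve only powers of $2$ and $i$ and factorials of integers less than $k$.

By Lemma \ref{lem:aux}, we find $a\doteq\prod_\psi\mathsf L(\psi)^{-1}$. Hence $\sum_\psi\ord\mathsf L(\psi)\le\ord\eta$.
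\end{proof}

\subsection{Proof of the main theorems}\label{sec:end}

\begin{theorem}\label{thm:unit}
The element $\Theta$ is a unit of $\cR$.
\end{theorem}

\begin{proof}
We keep $f$, $\Sigma$ and $F$ as in \S\ref{sec:bc}. Let $\psi\ne1$ be a character of $\Gal(F/\bQ)$, and let $\nu=(T_f,T_f',\psi)$. By Lemma \ref{lem:aux}, $\psi$ is non-trivial at every prime of $S$. By \eqref{eq:noroot}, no Euler factor of $\ad f\otimes\psi$ at a prime of $S$ has a pole at $0$.

Let $\phi=\phi_1\otimes\phi_2$ be the product of the normalized spherical vectors. Then $v=\phi\otimes c$ lies in the lattice $\Pi_\nu$. Indeed, $T_f^*$ lies in integral cohomology, and $\Sym^{k-2}$ is self-dual over $\Zp$. Depletion and twisting away from $p$ preserve integrality.

The function $\phi$ is not compactly supported, but we can reduce to that case. We have
\[
(U_p^n\phi)(a,b)=p^n\phi_1(p^na)\phi_2(p^nb)\qquad\text{if }a+b\in\Zp,
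\]
and $U_p^n\phi$ vanishes elsewhere. On $\bZ_p^2$ these functions satisfy a linear recurrence in $n$. Its polynomial $\mathcal Q$ is the Rankin--Selberg polynomial at $p$, and $\mathcal Q(1)=E_p\ne0$. So $\mathcal Q(U_p)\phi$ is compactly supported. As $\lambda$ and $\BF$ are $U_p$-invariant, Propositions \ref{prop:exp} and \ref{prop:trace} hold for $\phi$, with $I(\phi)$ summed as a rational function:
\[
I(\phi)=(1-\psi(p)^2)\,E_p^{-1}=(1+\psi(p))\,L_p(\ad f\otimes\psi,0).
\]
Put $z=\mathbf z(\nu)$. Then \eqref{eq:diag} gives
\begin{equation}\label{eq:anchor}
\Theta(\nu)\cdot\langle\lambda(v),z\rangle\doteq\frac{L_\Sigma(\ad f\otimes\psi,0)}{\pi^{k-1}\Omega_f^+\Omega_f^-}\ne0 .
\end{equation}

The quotient $\HH^1_{/f}=\HH^1(\Qp,A_f\otimes\psi)/\HH^1_f$ is free of rank one. The class $\lambda(v)$ is integral and lies in the image of $\exp$. It therefore defines an $\cO$-valued linear form on $\HH^1_{/f}$, and
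\[
\len(\HH^1_{/f}/\cO z)\le\ord\langle\lambda(v),z\rangle .
\]
Let $h^i_\ell$ be the length of $\HH^i(\bQ_\ell,D_\psi)$. Let $\Sel_0(\psi)\subseteq\Sel(\psi)$ consist of the classes that are trivial at $\Sigma$. Since $z$ is basic and non-zero, (B1) and Poitou--Tate duality give
\[
\len(\HH^1_{/f}/\cO z)=\len\Sel_0(\psi)+\sum_{\ell\in S}h^0_\ell .
\]
It follows that
\[
\len\Sel(\psi)\le\ord\langle\lambda(v),z\rangle+\sum_{\ell\in\Sigma}(h^1_\ell-h^0_\ell).
\]
The local Euler characteristic formula gives
\[
h^1_\ell-h^0_\ell=\ord\frac{L_\ell(\ad f\otimes\psi,0)}{L_\ell(\ad f\otimes\psi^{-1},1)}.
\]
The functional equation gives $L(\ad f\otimes\psi,0)\doteq\pi^{-2}L(\ad f\otimes\psi^{-1},1)$, as the conductor is prime to $p$. Combining these with \eqref{eq:anchor}, we find
\[
\len\Sel(\psi)\le\ord\mathsf L(\psi)-\ord\Theta(\nu).
\]

Sum over $\psi\ne1$, add \eqref{eq:DFG}, and compare with Proposition \ref{prop:bc}. The sum of the numbers $\ord\Theta(\nu)$ is at most $0$. Each of them is non-negative by Theorem \ref{thm:div}. So $\Theta$ takes a unit value, and it is a unit of the local ring $\cR$.
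\end{proof}

This completes the proof of Theorem \ref{thmC}.

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
By Theorem \ref{thm:unit}, the class $\Theta\mathbf z$ on the diagonal is basic. By \eqref{eq:rec}, its specialization at any newform $f$ satisfies \eqref{eq:interp} up to a constant unit. We define $z_f$ by removing this constant. Its image over $\Lambda$ is non-zero, so the last assertions of Theorem \ref{thmA} follow from (B1).

If $S=\{p\}$, we apply the result to $\{p,\ell\}$ and restrict to deformations and characters unramified at $\ell$. By (B2), the restricted class is the Euler factor at $\ell$ times a basic class for $S$. We cancel this factor, choosing $\ell$ inert in the cyclotomic $\Zp$-extension and such that $\bar\rho(\mathrm{Fr}_\ell)$ has distinct eigenvalues. The factor is then non-zero at every non-trivial $\chi$.
\end{proof}

\appendix
\section{Basic classes and tame deformations}\label{app}

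\subsection{Basic classes}\label{sec:basic}
Let $\cA$ be a Noetherian local ring, and let $C$ be a complex $\cA^{a+1}\to\cA^a$ in degrees $1$ and $2$. The signed maximal minors form a vector $z(C)\in\HH^1(C)$. Up to a unit it depends only on the quasi-isomorphism class of $C$, and it commutes with base change. The following properties are elementary.
\begin{itemize}
\item[(B1)] If $\cA$ is a regular domain and $z(C)\ne0$, then $\HH^2(C)$ is torsion. It has the same characteristic ideal as $\HH^1(C)/\cA z(C)$.
\item[(B2)] Let $C_0\to C\to Y$ be an exact triangle, where $Y$ is given by a square matrix $y$ in degrees $1$ and $2$. Then $z(C)$ is a unit times $\det(y)$ times the image of $z(C_0)$. When one allows ramification at a new prime, $\det(y)$ is the Euler factor at that prime.
\item[(B3)] The fiber of a map $\lambda\colon C_1\oplus C_2\to\cA[-1]$ has basic class
\[
\lambda(z(C_1))\,z(C_2)-\lambda(z(C_2))\,z(C_1).
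\]
\end{itemize}
For (B1), one uses the Smith normal form at each prime of height one. For (B2) and (B3), one expands the minors of a block triangular matrix.

\subsection{Tame deformations}\label{sec:tame}
Let $\cA$ be a complete Noetherian local $\cR_S$-algebra with finite residue field, and put $W=\WW\otimes\cA$. Let $\gp$ be a prime with residue field $\kk$. Assume that $T_1$ and $T_2^*$ are not twists of each other over $\overline\kk$. Cochains with coefficients in $\kk$ are continuous cochains over $\cA/\gp$, tensored with $\kk$.

For each $v\in S$, fix an exact triangle of perfect complexes
\[
C_v^+\to\RG(\bQ_v,W)\to C_v^- .
\]
Assume that $C_v^+\otimes\kk$ has cohomology in degrees at most $1$, and $C_v^-\otimes\kk$ in degrees at least $1$. Let $C$ be the fiber of $\RG(G_S,W)\to\bigoplus_vC_v^-$, and assume that its Euler characteristic is $-1$.

An \emph{auxiliary set of depth $i$} is a finite set $Q$ of primes that split completely in $\bQ(\mu_{p^i},v^{1/p^i}:v\in S)$. Each $w\in Q$ gives a cyclic field of degree $p^i$ and conductor $w$, in which all primes of $S$ split. Let $\Delta_Q$ be the Galois group of the compositum. Allowing ramification at $Q$ and keeping the conditions at $S$, we obtain a Selmer complex $C_Q$ over $\cA[\Delta_Q]$.

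\begin{propA}\label{prop:tame}
Let $b\in\HH^1(C)$. Suppose that for every auxiliary set $Q$ there is a class $b_Q\in\HH^1(C_Q)$ whose augmentation is a unit times $\prod_{w\in Q}E_w\cdot b$. Then $b\in\cA_\gp\cdot z(C_\gp)$.
\end{propA}

\begin{proof}
The computation with cochains in Steps 2 and 3 should be compared with \cite[\S4]{Xu}.

\emph{Step 1: the Galois image.} The representation $W_\kk$ is absolutely irreducible. Indeed, the constituents of $\overline W$ have dimensions $3$ and $1$. A subrepresentation or quotient of dimension one would make $T_1$ a twist of $T_2^*$.

Let $G_1\subset G_S$ be the subgroup fixing $\mu_{p^\infty}$ and all $v^{1/p^\infty}$ with $v\in S$. Call $\sigma\in G_1$ \emph{admissible} if $\sigma-1$ is invertible on $W_\kk$. Such elements exist. On the commutator subgroup of $G_1$ we have
\[
\det(1-\sigma\mid W)=\bigl(\tr(\sigma\mid T_1)-\tr(\sigma\mid T_2)\bigr)^2 ,
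\]
and both $T_i$ remain absolutely irreducible on this normal subgroup. If the traces always agreed over $\kk$, then $T_1$ would be a twist of $T_2^*$.

Put $X=\HH^1(C\otimes\kk)$ and $Y=\HH^2(C\otimes\kk)^*$. By our hypotheses and Poitou--Tate duality, $C\otimes\kk$ has no other cohomology, and
\[
X\subseteq\HH^1_S(W_\kk),\qquad Y\subseteq\HH^1_S(W'_\kk).
\]
These two subspaces are orthogonal at every place. Choose cocycles representing bases of both.

Let $N$ be the subgroup of $G_S$ acting trivially on $\mu_{p^\infty}$ and, over $\kk$, on $T_1$, $T_2$ and $\chi$. Let $N_1\subseteq N\cap G_1$ be the subgroup on which the cocycles of $Y$ vanish. We claim that $X$ injects into $\Hom(N_1,W_\kk)$.

The projective image of $\bar\rho$ has abelianization of order at most two. So there is an element $\zeta\in G_S$, of order prime to $p$, which is non-trivial on $\mu_p$ and for which $\bar\rho(\zeta)$ is scalar. It is central in $G_S/N$. It acts on $W_\kk$ by a scalar different from $1$, and trivially on $W'_\kk$.

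Suppose that $x\in X$ vanishes on $N_1$. Then $x(N\cap G_1)$ is fixed by $\zeta$, so it is zero. Next, $x(N)$ is fixed by $G_1$, so it is zero as well. Thus $x$ is inflated from $G_S/N$, and the central element $\zeta$ shows that $x=0$. This proves the claim. By irreducibility, if $x_1,\dots,x_n$ is a basis of $X$, then
\begin{equation}\label{eq:span}
\text{the vectors $(x_1(g),\dots,x_n(g))$, for $g\in N_1$, span $W_\kk^n$.}
\end{equation}

\emph{Step 2: a family of pairings.} For $x\in X$ and $s\in Y$, the class $x\cup s\in\HH^2_S(\kk(1))$ is locally trivial, hence trivial. Choose a cochain $e=e_{x,s}$, bilinear in $x$ and $s$, with $de=x\cup s$. For admissible $\sigma$, put
\[
s_\sigma=(\sigma-1)^{-1}s(\sigma),\qquad h_\sigma(x,s)=e(\sigma)+\langle x(\sigma),\sigma s_\sigma\rangle .
\]
If $g\in N_1$, then $g\sigma$ is admissible, and the cocycle relations give
\[
h_{g\sigma}(x,s)-h_\sigma(x,s)=e(g)+\langle x(g),s_\sigma\rangle .
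\]

We claim that the forms $h_\sigma$ span $(X\otimes Y)^*$. Suppose that they all kill $\sum_ax_a\otimes s_a$. For each $g\in N_1$, the sum $\sum_a\langle x_a(g),s_{a,\sigma}\rangle$ is then independent of $\sigma$. By \eqref{eq:span}, so is each $s_{a,\sigma}$. After subtracting a coboundary, $s_a$ therefore vanishes on the normal subgroup generated by the admissible elements. That subgroup has no invariants on $W'_\kk$. Hence $s_a=0$, which proves the claim.

\emph{Step 3: passage to the limit.} Choose admissible $\sigma_1,\dots,\sigma_r$ whose pairings form a basis of $(X\otimes Y)^*$. By Chebotarev's theorem, there are auxiliary sets $Q_i=\{w_{i,1},\dots,w_{i,r}\}$ of depth $i$ whose Frobenius elements tend to $\sigma_1,\dots,\sigma_r$. Write
\[
\cA[\Delta_{Q_i}]=\cA[[t_1,\dots,t_r]]/\bigl((1+t_a)^{p^i}-1\bigr)_a .
\]

The minimal complexes representing the $C_{Q_i}$ have bounded ranks. By compactness, we may pass to a subsequence along which their differentials, the classes $b_{Q_i}$ and the comparison maps with $C$ all converge. We obtain a perfect complex $C_\infty$ over $\cA[[t_1,\dots,t_r]]$ and a class $b_\infty\in\HH^1(C_\infty)$. The cone of $C\to C_\infty/(t)$ is the sum of the complexes $W\xrightarrow{1-\sigma_a}W$. So this map is a quasi-isomorphism at $\gp$, and $b_\infty$ reduces to a unit of $\cA_\gp$ times $b$.

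Localize at $(\gp,t)$. Then $C_\infty$ is represented by a matrix with $n-1$ rows and $n$ columns, with entries in the maximal ideal. Modulo $\gp$, the coefficient of $t_a$ in this matrix is a pairing on $X\times Y$. It is the limit of the Bockstein pairings $\langle\theta\cup x,s\rangle$, where $\theta$ is the additive character of conductor $w=w_{i,a}$.

Now $\theta\cup x\cup s=-d(\theta\cup e)$, and $\theta$ vanishes on the decomposition groups at $S$. So the pairing is a single local invariant at $w$. There $s$ is the coboundary of $s_{\mathrm{Fr}_w}$, and the invariant is that of
\[
\theta\cup(e+x\cup s_{\mathrm{Fr}_w}).
\]
The second factor is an unramified cocycle, and $\theta$ is totally ramified. The invariant is therefore a unit of $\bZ/p^i$ times $h_{\mathrm{Fr}_w}(x,s)$.

The only denominators in this computation that vary with $i$ are bounded powers of $\det(1-\mathrm{Fr}_w\mid W)$. These converge to an element outside $\gp$. After clearing denominators we have identities in $\cA/(\gp,p^i)$, which pass to the limit. Thus the coefficient of $t_a$ is a non-zero multiple of $h_{\sigma_a}$.

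It follows that the entries of the matrix form a regular system of parameters of the fiber of $\cA[[t]]_{(\gp,t)}$ over $\gp$. If $n=1$ there is nothing to prove. Otherwise the maximal minors generate an ideal of grade two in the fiber. By flatness, their ideal in $\cA[[t]]_{(\gp,t)}$ has grade at least two. By the Hilbert--Burch theorem, the kernel of the matrix is generated by the vector of maximal minors. So $b_\infty$ is a multiple of $z(C_\infty)$. Setting $t=0$ gives the proposition.
\end{proof}

\end{document}
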